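\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

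\title[A Wiener criterion for the Lasry--Lions problem]{A Wiener criterion for viscous Hamilton--Jacobi equations with infinite boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the bounded open sets on which the Lasry--Lions problem $-\Delta u+|Du|^q+\lambda u=f$, with $1<q<2$ and $u=+\infty$ on the boundary, has a solution. The necessary and sufficient condition is a Wiener test for the capacity of $W^{1,q/(q-1)}$. It is the same for every Hamiltonian with this growth, convex or not. We also prove that the solution is unique, and equal to the value of a state-constrained control problem, when the complement of the domain is uniformly thick. For $q<N/(N-1)$, and so in every planar domain, we determine exactly when that value is the unique solution. The main estimates come from changes of probability measure.
\end{abstract}

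\maketitle

\section{Introduction}

Lasry and Lions \cite{LL} studied a controller who must keep a Brownian motion inside a smooth bounded domain $\Omega\subset\R^N$, and who pays a multiple of $|a|^p$ per unit time for using a drift $a$. For $p>2$ they proved that the value function is the only solution of
\begin{equation}\label{eq:LL}
-\Delta u+|Du|^q+\lambda u=f\quad\text{in }\Omega,\qquad u=+\infty\quad\text{on }\partial\Omega,
\end{equation}
where $q=p/(p-1)\in(1,2)$. Their barriers are built from the distance function and need a smooth boundary. In this paper we find all bounded open sets on which \eqref{eq:LL} is solvable. When $p<N$, a solution exists if and only if
\begin{equation}\label{eq:test}
\int_0^1\frac{\capa\big(\overline B_r(z)\setminus\Omega\big)}{r^{N-2}}\,\frac{\ud r}{r}=\infty\qquad\text{for every }z\in\partial\Omega,
\end{equation}
where $\capa$ is the capacity of $W^{1,p}$. Theorem \ref{thm:wiener} covers all $p>2$. It derives the criterion from two-sided bounds whose constants do not depend on $\Omega$. Theorem \ref{thm:control} extends uniqueness and the control representation to a class of rough domains that contains all Lipschitz domains and all simply connected planar domains.

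Our starting point is the work of Bovo and De Angelis \cite{BDA} on stopper vs.\ singular-controller games with an absorbing boundary. They estimate penalised problems near the boundary by two devices. One is Fleming's logarithmic transform (cf.\ \cite[Ch.\ VI]{FS}). The other is a change of measure that removes the control until its energy reaches a prescribed level, and so shows that avoiding the boundary has a price. We carry these ideas over to rough boundaries in two steps.

(i) To bound the price from above we run the change of measure in the opposite direction. We \emph{add} the logarithmic drift $2pD\log\eta$, where $\eta$ vanishes near the complement of $\Omega$. If $\eta$ is subharmonic, the Girsanov density is at most a multiple of $\eta^p$, and this cancels exactly the singularity of the cost $|D\log\eta|^p$. An obstacle problem then supplies a subharmonic $\eta$ whose $p$-energy is bounded by the capacity.

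(ii) To obtain uniqueness we apply the energy cut-off of \cite{BDA} at every time along the controlled path. Together with the maximal theorem in the time variable, it gives a Hardy inequality for all admissible controls.
\medskip

On smooth domains, problem \eqref{eq:LL} and its variants are well understood, including fine boundary asymptotics (see, e.g., \cite{BG,LP,PV}). On general domains the model result concerns $\Delta u=u^q$. A Wiener test for its large solutions was found by Dhersin and Le Gall \cite{DL} for $q=2$ and by Labutin \cite{Lab} for all exponents. Marcus and V\'eron \cite{MV} obtained matching pointwise estimates. For absorption through the gradient, the $W^{1,p}$-capacity is known to govern removable sets \cite{BGV,NPV}. Sufficient conditions of Wiener type for parabolic equations containing both kinds of absorption appear in \cite{NV}. We know of no earlier necessary and sufficient condition for \eqref{eq:LL}.

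Two features separate \eqref{eq:LL} from $\Delta u=u^q$. A sum of solutions need not be a supersolution, so the complement of $\Omega$ cannot be split into pieces that are estimated one at a time. Moreover, the maximal solution is not comparable to a Wiener sum, because it is much larger in small cavities (Remark \ref{rem:sharp}). Step (i) deals with the first difficulty, since it adds up superharmonic cut-offs and not solutions. The second explains the form of our bounds.

Several other ingredients are borrowed. Capacitary test functions for equations with absorption go back to \cite{BP}. Our subsolutions use a potential inequality of the type introduced in \cite{MzV} and applied to Riccati equations in \cite{HMV}. The $W^{1,p}$ estimate for the obstacle problem is known in much greater generality \cite{BDM}, and we include a short proof of the case we need. The passage from a pointwise to an integral Hardy inequality through a maximal function follows \cite{Haj,KM}.

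\subsection{Possible applications}
We mention two settings covered by our results.

(\emph{Constraints with corners or slits}.) A state space defined by several simultaneous constraints is rarely smooth. Theorem \ref{thm:control} identifies the value function and an optimal feedback on polyhedra, and on planar domains with arbitrary slits.

(\emph{Control against an adversary}.) When an opponent also acts on the drift, the Hamiltonian is in general not convex. Theorem \ref{thm:wiener} shows that, as long as it remains comparable to $|\xi|^q$, the opponent does not change the class of domains on which the blow-up problem is solvable.
\medskip

{\bf An example.} Let $2<p<N-1$ and $\alpha\ge1$, and remove a spine from the unit ball:
\[
\Omega=B_1\setminus\{(x_1,x'):x_1\ge0,\ |x'|\le x_1^\alpha\}.
\]
Only the tip needs testing. A cylinder of unit length and small radius $\theta$ has capacity of order $\theta^{N-1-p}$ (cf.\ \cite{Maz}). Hence \eqref{eq:LL} is solvable if and only if $\alpha\le(N-3)/(N-1-p)$. For the Laplacian the tip is irregular whenever $\alpha>1$, so \eqref{eq:test} differs from Wiener's classical test.

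\subsection{Summary of the paper}
Section \ref{sec:setting} contains the assumptions and the two main theorems. The maximal solution is constructed in Section \ref{sec:max}, bounded from above in Section \ref{sec:upper} and bounded from below in Section \ref{sec:lower}. Section \ref{sec:control} treats the control problem. The obstacle estimate is proved in the appendix.

\section{Setting and main results}\label{sec:setting}

Fix $N\ge2$, $q\in(1,2)$ and $\lambda>0$, and set $p=q/(q-1)>2$. We often use $(p-1)q=p$ and $(p-1)(q-1)=1$. Let $\Omega\subset\R^N$ be open and bounded, $F=\R^N\setminus\Omega$ and $d(x)=\dist(x,F)$. Balls are denoted $B_r(x)$, with $B_r=B_r(0)$, and $r_k=2^{-k}$. We work on a filtered probability space satisfying the usual conditions, with filtration $(\cF_t)$ and an $N$-dimensional Brownian motion $W$.

\begin{assumption}[Hamiltonian]\label{ass:H}
The function $H:\Omega\times\R^N\to\R$ is locally Lipschitz and, for some $\Lambda\ge1$,
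\[
\Lambda^{-1}|\xi|^q-\Lambda\le H(x,\xi)\le\Lambda|\xi|^q .
\]
\end{assumption}

A bounded additive term in the upper bound can be removed by adding a constant to the unknown. Thus \eqref{eq:LL} is covered for every bounded, locally Lipschitz $f$.

\begin{problem}\label{prb}
Find $u\in C^2(\Omega)$ such that
\begin{equation}\label{eq:pde}
-\Delta u+H(x,Du)+\lambda u=0\quad\text{in }\Omega,
\end{equation}
and $u(x)\to+\infty$ as $d(x)\to0$.
\end{problem}

Solutions of Problem \ref{prb} are called \emph{large}. Equation \eqref{eq:pde} always has a maximal solution $U$ (Lemma \ref{lem:max}), so Problem \ref{prb} is solvable exactly when $U$ is large.

For compact $K\subset\R^N$ let
\[
\capa(K)=\inf\Big\{\int\big(|D\psi|^p+|\psi|^p\big)\ud y:\ \psi\in C_c^\infty(\R^N),\ \psi\ge1\text{ on }K\Big\}.
\]
This set function is monotone, subadditive and translation invariant. By a change of variables,
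\begin{equation}\label{eq:scale}
\capa(tK)\le t^{N-p}\capa(K)\quad\text{for }0<t\le1,\qquad\capa(2K)\le2^N\capa(K).
\end{equation}
For $x\in\R^N$ we define the rescaled capacity and the Wiener sum
\[
\kappa(x,r)=\capa\big(\{y\in\overline B_1:x+ry\in F\}\big),\qquad
\cW(x)=\sum_{k\ge0}r_k^{2-p}\kappa(x,r_k).
\]
If $p<N$, Sobolev's inequality shows that $\kappa(x,r)$ is comparable to $r^{p-N}\capa(F\cap\overline B_r(x))$ for $r\le1$. Then $\cW(z)=\infty$ is the condition in \eqref{eq:test}.

\begin{theorem}\label{thm:wiener}
Let Assumption \ref{ass:H} hold. There are $c,C>0$, depending only on $N,q,\lambda,\Lambda$, such that
\begin{equation}\label{eq:twosided}
c\,\cW(x)-C\le U(x)\le C\big(1+\cW(x)\big)^{\frac p{p-2}},\qquad x\in\Omega.
\end{equation}
For $z\in\partial\Omega$, we have $U(x)\to\infty$ as $x\to z$ if and only if $\cW(z)=\infty$. Consequently, Problem \ref{prb} has a solution if and only if $\cW(z)=\infty$ for all $z\in\partial\Omega$.
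\end{theorem}

\begin{remark}\label{rem:sharp}
Neither exponent in \eqref{eq:twosided} can be improved. On a smooth domain the solution of \eqref{eq:LL} and $\cW$ are both of order $d^{2-p}$ near the boundary \cite{LL}. If $\Omega=B_\rho$ with $\rho$ small, then $\cW(0)$ is of order $\rho^{2-p}$. On the other hand $\theta\rho^{-p}(\lambda^{-1}+|y|^2)$ is a subsolution for small $\theta$, so $U(0)\ge c\rho^{-p}$.
\end{remark}

For the control problem we take $H(x,\xi)=|\xi|^q-f(x)$, with $f\ge0$ Lipschitz on $\R^N$. Put $\ell(a)=(q-1)q^{-p}|a|^p$, so that $|\xi|^q=\sup_a\{-a\cdot\xi-\ell(a)\}$. The class $\cA_x$ consists of the progressively measurable processes $a$, with paths in $L^p_{loc}$, for which
\[
X_t=x+\int_0^ta_s\,\ud s+\sqrt2\,W_t
\]
belongs to $\Omega$ for all $t\ge0$, a.s. The cost and the value are
\[
\cJ_x(a)=\E\Big[\int_0^\infty\e^{-\lambda t}\big(f(X_t)+\ell(a_t)\big)\ud t\Big],\qquad V(x)=\inf_{a\in\cA_x}\cJ_x(a).
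\]

\begin{theorem}\label{thm:control}
Let $H=|\xi|^q-f$ be as above, and assume one of the following:
\begin{itemize}
\item[{\bf A.1}] There is $c_0>0$ such that $\PP\big(x+\sqrt2W_t\in F\text{ for some }t\le d(x)^2\big)\ge c_0$ for all $x\in\Omega$.
\item[{\bf A.2}] $p>N$, and $F\cap B_r(z)$ is non-polar for all $z\in\partial\Omega$ and $r>0$.
\end{itemize}
Then $V=U$, this function is the unique solution of Problem \ref{prb}, and the feedback $-q|DU|^{q-2}DU$ is optimal. Conversely, if $p>N$ and {\bf A.2} fails, then $V$ is not large.
\end{theorem}

Condition {\bf A.1} holds if $F$ fills a fixed proportion of every small ball centred on $\partial\Omega$, as it does for Lipschitz domains. The inequality $p>N$ means $q<N/(N-1)$, and it is automatic for $N=2$. We do not settle uniqueness when $p\le N$ and {\bf A.1} fails.

\subsection{A summary of the proofs}
The argument has four parts.
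\begin{itemize}
\item[(a)] We obtain $U$ from Dirichlet problems in which leaving the domain is penalised by a large constant. For $p>N$ points have positive capacity and explicit barriers prove Theorem \ref{thm:wiener}.
\item[(b)] For $p\le N$ we cover $F$ by superharmonic functions, one on each dyadic annulus. The change of measure in Lemma \ref{lem:girs} turns their sum into an upper bound for $U$.
\item[(c)] Capacitary measures on the same annuli give an explicit subsolution (Lemma \ref{lem:sub}), hence the lower bound.
\item[(d)] Lemma \ref{lem:energy} shows that an admissible control spends a definite amount of energy whenever the state is near $F$. The resulting Hardy inequality justifies a verification argument for $U$.
\end{itemize}
Constants $c,C>0$ may change from line to line. They depend only on $N,q,\lambda,\Lambda$, except in Section \ref{sec:control}, where they may also depend on $\Omega$ and $f$.

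\section{A penalised problem and the maximal solution}\label{sec:max}

Since $\lambda>0$, a $C^2$ subsolution of \eqref{eq:pde} minus a $C^2$ supersolution has no positive interior maximum. We call this fact \emph{comparison}. We also use two classical results for equations with at most quadratic growth in the gradient (cf.\ \cite{AC} and \cite[Ch.\ 4]{LU}). On a smooth open set $D\Subset\Omega$, equation \eqref{eq:pde} with constant boundary values has a solution in $C^2(\overline D)$. A locally bounded family of solutions is relatively compact in $C^2_{loc}$.

Fix smooth open sets $\Omega_n\Subset\Omega_{n+1}$ with union $\Omega$.

\begin{lemma}\label{lem:max}
There are large solutions $U_n$ in $\Omega_n$ which decrease to a solution $U$ of \eqref{eq:pde}, and
\begin{equation}\label{eq:KO}
0\le U\le C(1+d^{-p}).
\end{equation}
Every subsolution in $C^2(\Omega)$ is at most $U$. Moreover, if $B$ is a ball and $w\in C^2(B\cap\Omega)\cap C(\overline B\cap\Omega)$ is a subsolution with $w\le0$ on $\partial B\cap\Omega$, then $w\le U$ in $B\cap\Omega$.
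\end{lemma}

\begin{proof}
Let $\psi(y)=(1-|y|^2)^{2-p}$ on $B_1$. We have $\Delta\psi\le C(1-|y|^2)^{-p}$, and $|D\psi|^q\ge c(1-|y|^2)^{-p}$ for $|y|\ge1/2$. Choosing first $A$ and then $A'$ large, the function
\[
y\mapsto Ar^{2-p}\psi\big((y-x)/r\big)+A'r^{-p}
\]
is a supersolution in $B_r(x)\Subset\Omega$ for every $r\le1$. So any solution in a neighbourhood of $\overline B_r(x)$ is at most $Cr^{-p}$ at $x$.

Let $U_{n,M}$ solve \eqref{eq:pde} in $\Omega_n$ with boundary value $M\ge0$. These functions are non-negative, because $0$ is a subsolution. They increase with $M$ and are locally bounded. Their limit $U_n$ is a solution, and it is large in $\Omega_n$ because $U_n\ge U_{n,M}$ for every $M$. Comparison gives $U_{n+1}\le U_n$, so $U=\lim_nU_n$ is a solution satisfying \eqref{eq:KO}. The last two claims follow by comparison with $U_n$ on $\Omega_n$ and on $B\cap\Omega_n$, respectively.
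\end{proof}

\begin{lemma}\label{lem:subcrit}
Theorem \ref{thm:wiener} holds when $p>N$.
\end{lemma}

\begin{proof}
Here $\capa(\{0\})>0$. Thus $\kappa(x,r)$ lies between two positive constants for $r\ge d(x)$, and it vanishes for $r<d(x)$. So $\cW=\infty$ on $\partial\Omega$, and $1+\cW$ is comparable to $1+d^{2-p}$ in $\Omega$. The upper bound is then \eqref{eq:KO}. For $z\in\partial\Omega$, the function $w(y)=\theta(|y-z|^{2-p}-\rho^{2-p})$ satisfies, in $B_\rho(z)\setminus\{z\}$,
\[
-\Delta w+\Lambda|Dw|^q+\lambda w\le\big(-\theta(p-2)(p-N)+\Lambda\theta^q(p-2)^q+\lambda\theta\rho^2\big)|y-z|^{-p}.
\]
The right-hand side is negative for small $\theta$ and $\rho$. Lemma \ref{lem:max} gives $U\ge\theta(d^{2-p}-\rho^{2-p})$, which proves the remaining claims.
\end{proof}

In the next two sections we assume $2<p\le N$, so that $N\ge3$. We write $G(y)=c_N|y|^{2-N}$ for the fundamental solution of $-\Delta$, and $G\sigma$ for its convolution with a function or measure $\sigma$.

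\section{An upper bound for the maximal solution}\label{sec:upper}

The next estimate applies to interior and boundary points alike. Its probabilistic ingredient is stated and proved afterwards, in Lemma \ref{lem:girs}.

\begin{proposition}\label{prop:upper}
If $x\in\overline\Omega$ and $\cW(x)<\infty$, then for every $s>0$
\[
\inf_{\Omega\cap B_s(x)}U\le C\big(1+\cW(x)\big)^{\frac p{p-2}}.
\]
\end{proposition}

\begin{proof}
Take $x=0$. Set $\kappa_k=\kappa(0,r_k)+r_k^{p-1}$ and $S=\sum_kr_k^{2-p}\kappa_k=\cW(0)+2$. Let $\eps\in(0,1)$ be a constant to be fixed in Step 1. Let $j$ be the least index with $r_j^{p-2}S\le\eps$, and put $\rho=r_j$. Then
\begin{equation}\label{eq:rho}
S\le\rho^{2-p}\le CS/\eps,\qquad\kappa_k\le\eps(r_k/\rho)^{p-2}\quad\text{for }k\ge j.
\end{equation}
It suffices to consider $s=r_n$ with $n\ge j+2$. Writing $\langle y\rangle=|y|\vee s$, we will use
\begin{equation}\label{eq:avg}
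\fint_{B_s}G(y-z)\,\ud y\le C\langle z\rangle^{2-N}.
\end{equation}

{\bf Step 1.} We construct a cut-off. Let $K_k=F\cap\{r_k/2\le|y|\le r_k\}$ for $j\le k<n$, and $K_n=F\cap\overline B_s$. Lemma \ref{lem:obst} provides smooth functions $\nu_k\ge0$, supported in $B_2$, such that
\[
G\nu_k>1\ \text{ on }r_k^{-1}K_k,\qquad\|DG\nu_k\|_{L^p}+\|\nu_k\|_{L^1}\le C\kappa_k^{1/p}.
\]
For $k<n$, $\nu_k$ also vanishes on $B_{1/4}$. Put $\varphi_k(y)=(G\nu_k)(y/r_k)$ and $\varphi=\sum_{k=j}^n\varphi_k$. Then $\varphi$ is smooth, non-negative and superharmonic, and $\varphi>1$ on $F\cap\overline B_\rho$. By a rescaled form of \eqref{eq:avg} and by \eqref{eq:rho},
\begin{equation}\label{eq:small}
\fint_{B_s}\varphi\le C\sum_{k=j}^n\kappa_k^{1/p}\le C\eps^{1/p}\le\frac14,
\end{equation}
where the last inequality fixes $\eps$.

Let $\omega_k(y)=\langle y\rangle/r_k+r_k/\langle y\rangle$. Since $\sum_k\omega_k^{1-q}\le C$, H\"older's inequality gives $|D\varphi|^p\le C\sum_k\omega_k|D\varphi_k|^p$. With $m(z)=|z|\vee(s/r_k)$,
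\[
\int\omega_k|D\varphi_k|^p\langle y\rangle^{2-N}\ud y=r_k^{2-p}\int\big(m^{3-N}+m^{1-N}\big)|DG\nu_k|^p\,\ud z .
\]
The weight on the right is bounded, except on $B_{1/8}$ when $k<n$. In that case it is at most $2|z|^{1-N}$ on $B_{1/8}$, where also $|DG\nu_k|\le C\|\nu_k\|_{L^1}$. So the last integral is at most $C\kappa_k$, and
\begin{equation}\label{eq:energy}
\int|D\varphi|^p\langle y\rangle^{2-N}\ud y\le CS,\qquad\int_{B_\rho}|D\varphi|^p\le C\rho^{N-2}S\le C\rho^{N-p}.
\end{equation}
Set $\eta=(1-\varphi)^+$ and $w=U\eta^p$ on $\overline B_\rho$, with $w=0$ on $F$. Since $\eta$ vanishes near $F\cap\overline B_\rho$, the function $w$ is continuous.

{\bf Step 2.} We bound $w$ in $L^1$. Take $\zeta\in C_c^\infty(B_\rho)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\rho/2}$ and $|D\zeta|\le C/\rho$. The Lipschitz function $\phi=\zeta\eta$ has compact support in $\Omega$. Multiplying \eqref{eq:pde} by $\phi^p$ gives
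\[
\int\big(\lambda U+\Lambda^{-1}|DU|^q-\Lambda\big)\phi^p\le p\int\phi^{p-1}|DU||D\phi|\le\Lambda^{-1}\int|DU|^q\phi^p+C\int|D\phi|^p .
\]
By \eqref{eq:energy} we conclude that
\begin{equation}\label{eq:L1}
\int_{B_{\rho/2}}w\le C\rho^{N-p}.
\end{equation}

{\bf Step 3.} Let $R\in[\rho/4,\rho/2]$, and let $h_R$ be the harmonic function in $B_R$ with boundary values $w$. Lemma \ref{lem:girs} below implies
\[
w\le h_R+C\,G\big[(1+|D\varphi|^p)\one_{B_\rho}\big]\quad\text{in }B_R.
\]
Averaging over $B_s$ and using \eqref{eq:avg} and \eqref{eq:energy} yields $\fint_{B_s}w\le\fint_{\partial B_R}w+CS$. We now average over $R$ and use \eqref{eq:L1} and \eqref{eq:rho} to obtain $\fint_{B_s}w\le C\rho^{-p}$.

By \eqref{eq:small}, we have $\eta\ge1/2$ on at least half of $B_s$, and those points belong to $\Omega$. Therefore $\inf_{\Omega\cap B_s}U\le C\rho^{-p}\le CS^{p/(p-2)}$.
\end{proof}

\begin{lemma}\label{lem:girs}
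Let $\varphi\ge0$ be smooth and superharmonic, with $\varphi>1$ on $F\cap\overline B_R$. Let $\eta=(1-\varphi)^+$ and $w=U\eta^p$, with $w=0$ on $F$. For $y\in B_R$, let $\tau$ be the exit time of $X=y+\sqrt2W$ from $B_R$. Then
\[
w(y)\le\E\Big[w(X_\tau)+C\int_0^\tau\big(1+|D\varphi(X_t)|^p\big)\ud t\Big].
\]
\end{lemma}

\begin{proof}
We may assume $\eta(y)>0$. Let $\tau_n=\tau\wedge n\wedge\inf\{t:\eta(X_t)\le1/n\}$. Up to time $\tau_n$ the process stays in a compact subset of $\Omega$, and $\gamma_t=(D\log\eta)(X_t)$ is bounded. Hence
\[
Z_t=\exp\Big(\sqrt2\,p\int_0^{t\wedge\tau_n}\gamma_s\cdot\ud W_s-p^2\int_0^{t\wedge\tau_n}|\gamma_s|^2\ud s\Big)
\]
defines a probability $\ud\Q=Z_{\tau_n}\ud\PP$, under which $X$ has drift $2p\gamma$ until $\tau_n$. It\^o's formula for $\log\eta$ shows that, for $t\le\tau_n$,
\[
p\log\frac{\eta(X_t)}{\eta(y)}-\log Z_t=\int_0^t\Big(p\,\frac{\Delta\eta}{\eta}(X_s)+(p^2-p)|\gamma_s|^2\Big)\ud s\ge0 .
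\]
That is,
\begin{equation}\label{eq:density}
\eta(y)^pZ_t\le\eta(X_t)^p .
\end{equation}

By \eqref{eq:pde}, $U\ge0$ and Young's inequality, we have $\Delta U+b\cdot DU\ge-C(1+|b|^p)$ for every $b\in\R^N$. Dynkin's formula under $\Q$ therefore gives
\[
U(y)\le\E\Big[Z_{\tau_n}U(X_{\tau_n})+C\int_0^{\tau_n}Z_t\big(1+|\gamma_t|^p\big)\ud t\Big].
\]
Multiply by $\eta(y)^p$, and use \eqref{eq:density} together with $\eta(X_t)|\gamma_t|=|D\varphi(X_t)|$ and $\eta\le1$. This proves the claim with $\tau_n$ in place of $\tau$. As $n\to\infty$, $w(X_{\tau_n})$ converges boundedly, either to $w(X_\tau)$ or to $0$. Since $w\ge0$, the result follows.
\end{proof}

\section{A lower bound for the maximal solution}\label{sec:lower}

Put $\gamma^*=\capa(\overline B_1)$. The lower bound uses a subsolution which we construct in Lemma \ref{lem:sub}, after the proof.

\begin{proposition}\label{prop:lower}
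We have $U\ge c\,\cW-C$ in $\Omega$.
\end{proposition}

\begin{proof}
Consider the point $0\in\Omega$. Let $K_k=F\cap\{r_k/2\le|y|\le r_k\}$ and $\gamma_k=\capa(r_k^{-1}K_k)\le\gamma^*$. Only finitely many $K_k$ are non-empty. Subadditivity and \eqref{eq:scale} give $\kappa(0,r_k)\le\sum_{i\ge k}(r_i/r_k)^{N-p}\gamma_i$. Since $N\ge3$,
\[
\cW(0)\le\sum_ir_i^{2-p}\gamma_i\sum_{k\le i}(r_i/r_k)^{N-2}\le2\sum_ir_i^{2-p}\gamma_i .
\]

Let $\eps_1$ be the constant of Lemma \ref{lem:sub}, and fix $k_0$ with $\lambda r_{k_0}^2\le\eps_1$. Put $S=\max_{k\ge k_0}r_k^{2-p}\gamma_k$, and let $j\ge k_0$ be the least index with $\gamma^*r_j^{2-p}\ge S$. The maximum defining $S$ is attained at some $k\ge j$. By minimality of $j$, the terms $r_k^{2-p}\gamma_k$ with $k_0\le k<j$ add up to at most $CS$. Hence, with $\rho=r_j$,
\[
\cW(0)\le C+C\sum_{k\ge j}r_k^{2-p}\gamma_k,\qquad\gamma_k\le\gamma^*(r_k/\rho)^{p-2}\quad\text{for }k\ge j .
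\]
Lemma \ref{lem:sub} applies to the sets $\rho^{-1}K_{j+k}$, $k\ge0$, and yields a function $w$. Because $\lambda\rho^2\le\eps_1$, the function $\rho^{2-p}w(\cdot/\rho)$ is a subsolution of \eqref{eq:pde} in $B_{4\rho}\cap\Omega$. It is non-positive on $\partial B_{4\rho}$. By Lemma \ref{lem:max},
\[
U(0)\ge\rho^{2-p}w(0)\ge c\sum_{k\ge j}r_k^{2-p}\gamma_k.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sub}
There is $\eps_1=\eps_1(N,q)>0$ with the following property. Let $K_k\subset\{r_k/2\le|y|\le r_k\}$, $0\le k\le n$, be compact sets with union $K$, and assume $\gamma_k:=\capa(r_k^{-1}K_k)\le\gamma^*r_k^{p-2}$. Then there is $w\in C^2(B_4\setminus K)\cap C(\overline B_4\setminus K)$ such that
\[
-\Delta w+\Lambda|Dw|^q+\eps_1w^+\le0\ \text{ in }B_4\setminus K,\qquad w\le0\ \text{ on }\partial B_4,\qquad w(0)\ge c\sum_kr_k^{2-p}\gamma_k .
\]
\end{lemma}

\begin{proof}
Write $I\sigma(y)=\int|y-z|^{1-N}\sigma(\ud z)$. Recall that $|DG\sigma|\le C_NI\sigma$, and that $G\sigma$ is a constant multiple of $I[I\sigma]$. Let $g_1$ be the Bessel kernel of order one, which is comparable to $|y|^{1-N}$ on bounded sets. We use the following fact \cite[Sections 2.2, 2.3 and Thm.\ 2.6.3]{AH}: every compact set carries a positive measure $\hat\mu$, of mass comparable to its capacity, with $g_1*(g_1*\hat\mu)^{q-1}\le C$ on $\R^N$.

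Let $\hat\mu_k$ be this measure for $r_k^{-1}K_k$. Define
\[
\mu_k(E)=r_k^{N-p}\hat\mu_k(E/r_k),\qquad\mu=\sum_k\mu_k,\qquad v=I\mu,
\]
and let $\hat v_k=I\hat\mu_k$. We may assume $\mu\ne0$, as otherwise $w=0$ will do.

{\bf Step 1.} We show that
\begin{equation}\label{eq:nonlin}
I\big[v^{q-1}\one_{B_4}\big]\le C\quad\text{on }\R^N.
\end{equation}
Since $q-1<1$, we have $v^{q-1}\le\sum_k(I\mu_k)^{q-1}$. By scaling,
\[
I\big[(I\mu_k)^{q-1}\one_{B_4}\big](y)=I\big[\hat v_k^{q-1}\one_{B_{4/r_k}}\big](y/r_k).
\]
We split the last potential into the contributions of $A=\{1/4\le|z|\le2\}$ and of its complement.

On $A'=\{1/8\le|y|\le4\}$ we have $I[\hat v_k^{q-1}\one_A]\le C$, by the choice of $\hat\mu_k$. Outside $A'$, Jensen's inequality gives $I[\hat v_k^{q-1}\one_A]\le C(\int_A\hat v_k)^{q-1}\le C\gamma_k^{q-1}$.

For $z\notin A$ we have $\hat v_k(z)\le C\gamma_k(1+|z|)^{1-N}$. Since $p\le N$, this gives $\hat v_k(z)^{q-1}\le C\gamma_k^{q-1}(1+|z|)^{-1}$. By rearrangement, the complement of $A$ contributes at most
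\[
C\gamma_k^{q-1}\int_{B_{4/r_k}}|z|^{1-N}(1+|z|)^{-1}\ud z\le C(k+1)\gamma_k^{q-1}.
\]
Each $y$ belongs to at most six of the sets $r_kA'$, and $\sum_k(k+1)\gamma_k^{q-1}\le C$ by assumption. This proves \eqref{eq:nonlin}.

{\bf Step 2.} Let $h=(1+v^{q-1})\one_{B_4}$, so that $Ih\le C$. The triangle inequality implies
\[
|y-z|^{1-N}|z-z'|^{1-N}\le2^{N-1}|y-z'|^{1-N}\big(|y-z|^{1-N}+|z-z'|^{1-N}\big).
\]
Integrating against $h(z)\,\ud z\,\mu(\ud z')$ gives $I[hv]\le C_1v$ on $\R^N$, with $C_1=C_1(N,q)$. Applying $I$ once more gives $G[hv]\le C_1G\mu$.

With $\delta=1/(4C_1)$ and $b=\max_{\partial B_4}G\mu$, set
\[
w=\theta\big(G\mu-\delta\,G[hv]-b\big).
\]
The integrable function $hv$ is smooth in $B_4\setminus K$ and locally bounded off $K$, so $w$ has the stated regularity. Clearly $w\le0$ on $\partial B_4$. In $B_4\setminus K$,
\[
-\Delta w=-\theta\delta(v+v^q),\qquad|Dw|\le2C_N\theta v,\qquad w^+\le\theta G\mu\le5c_N\theta v .
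\]
The differential inequality follows if $\eps_1=\delta/(5c_N)$ and $\theta$ is so small that $\Lambda(2C_N\theta)^q\le\theta\delta$. Finally, $\supp\mu\subset\overline B_1$ implies $b\le3^{2-N}G\mu(0)\le G\mu(0)/3$. Hence
\[
w(0)\ge\tfrac13\theta\,G\mu(0)\ge c\sum_kr_k^{2-N}r_k^{N-p}\gamma_k.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:wiener}}]
By Lemma \ref{lem:subcrit} we may assume $p\le N$. Propositions \ref{prop:upper} and \ref{prop:lower} and the continuity of $U$ give \eqref{eq:twosided}.

Let $z\in\partial\Omega$. If $\cW(z)<\infty$, Proposition \ref{prop:upper} shows that $\liminf_{x\to z}U(x)<\infty$. Suppose that $\cW(z)=\infty$. By \eqref{eq:scale}, $\kappa(z,r)\le2^N\kappa(x,2r)$ whenever $|x-z|\le r$. Hence $\cW(x)\to\infty$ as $x\to z$, and so does $U(x)$. The last assertion follows from the maximality of $U$ and the compactness of $\partial\Omega$.
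\end{proof}

\section{Value of the state-constrained problem}\label{sec:control}

From now on $H=|\xi|^q-f$, and $p>2$ is arbitrary. We begin with the Hardy inequality. Its proof relies on the energy estimate in Lemma \ref{lem:energy}, which follows it.

\begin{proposition}\label{prop:hardy}
Assume {\bf A.1} or {\bf A.2}. There is $d_0>0$ such that $V(x)\ge c\,d(x)^{2-p}$ whenever $d(x)\le d_0$. Moreover, for all $x\in\Omega$ and $a\in\cA_x$,
\begin{equation}\label{eq:hardy}
\E\Big[\int_0^\infty\e^{-\lambda t}d(X_t)^{-p}\,\ud t\Big]\le C\big(1+\cJ_x(a)\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $d_t=d(X_t)$. Lemma \ref{lem:energy} gives $m\in[2,p)$ and $L>0$, independent of $x$ and $a$, such that for every $t\ge0$
\begin{equation}\label{eq:claim}
\E\Big[\int_0^\infty\e^{-s/(Ld_t^2)}|a_{t+s}|^m\,\ud s\,\Big|\,\cF_t\Big]\ge c\,d_t^{2-m}.
\end{equation}
Choose $d_0$ with $2\lambda Ld_0^2\le1$. For $t=0$ and $d(x)\le d_0$, H\"older's inequality turns \eqref{eq:claim} into $\E\int_0^\infty\e^{-\lambda s}|a_s|^p\ud s\ge c\,d(x)^{2-p}$. This is the first assertion.

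Let $g(s)=\e^{-\lambda ms/p}|a_s|^m$ and $g^*(t)=\sup_{\delta>0}\delta^{-1}\int_t^{t+\delta}g$. On $\{d_t\le d_0\}$ the integral in \eqref{eq:claim} is at most
\[
\e^{\lambda mt/p}\int_0^\infty\e^{-s/(2Ld_t^2)}g(t+s)\,\ud s\le2Ld_t^2\,\e^{\lambda mt/p}g^*(t).
\]
By Jensen's inequality,
\[
\e^{-\lambda t}d_t^{-p}\le\e^{-\lambda t}d_0^{-p}+C\,\E\big[g^*(t)^{p/m}\,\big|\,\cF_t\big].
\]
Since $p/m>1$, the Hardy--Littlewood maximal theorem gives $\int_0^\infty(g^*)^{p/m}\ud t\le C\int_0^\infty\e^{-\lambda t}|a_t|^p\ud t$ along every path. Integrating in $t$ and taking expectations proves \eqref{eq:hardy}.
\end{proof}

\begin{lemma}\label{lem:energy}
Under {\bf A.1} or {\bf A.2}, estimate \eqref{eq:claim} holds for some $m\in[2,p)$ and $L>0$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Assume {\bf A.1}. Following \cite{BDA}, we remove the control until its energy reaches a fixed level. Let
\[
\sigma=\inf\Big\{s\ge t:\int_t^s|a_u|^2\ud u\ge1\Big\}\wedge(t+d_t^2),\qquad
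Z=\exp\Big(-\frac1{\sqrt2}\int_t^\sigma a_u\cdot\ud W_u-\frac14\int_t^\sigma|a_u|^2\ud u\Big).
\]
Then $\E[Z|\cF_t]=1$ and $\E[Z^2|\cF_t]\le\e^{1/2}$. Under $\ud\Q=Z\,\ud\PP$, the process $\widetilde W=W+2^{-1/2}\int_0^\cdot a_u\one_{[t,\sigma]}(u)\,\ud u$ is a Brownian motion.

Let $E$ be the event that $Y_s=X_t+\sqrt2(\widetilde W_s-\widetilde W_t)$ visits $F$ during $[t,t+d_t^2]$. By {\bf A.1} and the Cauchy--Schwarz inequality,
\[
c_0\le\Q(E|\cF_t)\le\e^{1/4}\,\PP(E|\cF_t)^{1/2}.
\]
We have $Y=X$ on $[t,\sigma]$, and $X$ never visits $F$. So on $E$ we must have $\sigma<t+d_t^2$, and hence $\int_t^{t+d_t^2}|a_u|^2\ud u\ge1$. This proves \eqref{eq:claim} with $m=2$ and $L=1$.

{\bf Step 2.} Assume {\bf A.2}. Fix $m\in(N,p)$, let $m'=m/(m-1)$, and put $\beta=N-(N-1)m'\in(0,1)$. The function
\[
\omega(y)=\int_{|y|\wedge1}^1s^{1-N}(1-s^\beta)^2\,\ud s
\]
is $C^2$ away from the origin. For $0<|y|<1$ we have $\Delta\omega=2\beta|y|^{\beta-N}(1-|y|^\beta)$, and both $\omega$ and $|D\omega|^{m'}$ are at most $|y|^{\beta-N}(1-|y|^\beta)$. Thus $\Delta\omega\ge\beta\omega+\beta|D\omega|^{m'}$ on $\R^N\setminus\{0\}$.

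Given $z\in\partial\Omega$ and $r>0$, the non-polar set $F\cap B_{r/4}(z)$ carries a compactly supported probability measure $\mu$ whose Newtonian potential (logarithmic if $N=2$) is bounded above. Then
\[
w(y)=r^{2-m}\int\omega\big((y-z')/r\big)\,\mu(\ud z')
\]
is bounded and belongs to $C^2(\Omega)$. It satisfies $w\ge c\,r^{2-m}$ on $B_{r/4}(z)$. By Young's inequality,
\[
\Delta w+b\cdot Dw-\beta r^{-2}w\ge-C|b|^m\quad\text{in }\Omega,\quad\text{for all }b\in\R^N,
\]
with $c,C$ independent of $z$, $r$ and $\mu$. We apply It\^o's formula from time $t$, localised by the exit times from $\Omega_n$. These tend to infinity and $w$ is bounded, so
\[
w(X_t)\le C\,\E\Big[\int_0^\infty\e^{-\beta s/r^2}|a_{t+s}|^m\,\ud s\,\Big|\,\cF_t\Big].
\]
Almost surely this holds for all rational $r$ and all $z$ in a countable dense subset of $\partial\Omega$. One such pair satisfies $4d_t<r<8d_t$ and $X_t\in B_{r/4}(z)$. Hence \eqref{eq:claim} holds with $L=64/\beta$.
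\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:control}}]
{\bf Step 1.} Let $u$ be a large solution in a bounded open set $D$, and let $x\in D$. By comparison $u\ge0$. The drift $a^u=-q|Du|^{q-2}Du$ is locally bounded, so $\ud X=a^u(X)\,\ud t+\sqrt2\,\ud W$ has a strong solution until it leaves $D$ \cite{Ver}. Moreover,
\[
\Delta u+a^u\cdot Du-\lambda u=-f-\ell(a^u).
\]
Let $\tau_n$ be the exit time from $\{u<n\}$, whose closure is a compact subset of $D$. For $T>0$,
\[
u(x)=\E\Big[\e^{-\lambda(\tau_n\wedge T)}u(X_{\tau_n\wedge T})+\int_0^{\tau_n\wedge T}\e^{-\lambda t}\big(f+\ell(a^u)\big)(X_t)\,\ud t\Big].
\]
It follows that $\PP(\tau_n\le T)\le\e^{\lambda T}u(x)/n$. So $X$ never leaves $D$, and the cost of the feedback is at most $u(x)$.

Taking $D=\Omega$ shows that $V\le u$ for every large solution $u$. Taking $D=\Omega_n$ gives $V\le U_n$ on $\Omega_n$, hence $V\le U$. Under {\bf A.1} or {\bf A.2}, Proposition \ref{prop:hardy} then yields
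\begin{equation}\label{eq:rate}
U\ge c\,d^{2-p}\quad\text{where }d\le d_0.
\end{equation}
In particular $U$ is large.

{\bf Step 2.} We prove $U\le V$. We use the interior gradient bound of \cite[Appendix]{LL}: a solution of $-\Delta u+|Du|^q+\lambda'u=f'$ in $B_1$, with $\lambda'\ge0$, has $|Du(0)|$ bounded in terms of $N$, $q$, $\|Df'\|_\infty$ and an upper bound for $f'-\lambda'u$. Applied to $r^{p-2}U(x+r\,\cdot)$ with $r=d(x)/2$, it gives $|DU|\le Cd^{1-p}$. By \eqref{eq:KO}, for large $M$ the set $\{U\ge M\}$ is contained in $\{d\le d_0\}$. Using \eqref{eq:KO} and \eqref{eq:rate}, we obtain
\begin{equation}\label{eq:error}
U+|DU|^2/U\le Cd^{-p}\quad\text{on }\{U\ge M\}.
\end{equation}

Let $\chi$ be smooth, concave and non-decreasing, with $\chi(s)=s$ for $s\le1$ and $\chi$ constant on $[2,\infty)$. Put $u_M=M\chi(U/M)$. This function is bounded, and its derivatives have compact support in $\Omega$. For every $b\in\R^N$ we have $\Delta U+b\cdot DU\ge\lambda U-f-\ell(b)$. Together with \eqref{eq:error}, this gives
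\[
\Delta u_M+b\cdot Du_M-\lambda u_M\ge-f-\ell(b)-Cd^{-p}\one_{\{U\ge M\}}.
\]
If $a\in\cA_x$ has finite cost, It\^o's formula yields
\[
u_M(x)\le\cJ_x(a)+C\,\E\Big[\int_0^\infty\e^{-\lambda t}d(X_t)^{-p}\one_{\{U(X_t)\ge M\}}\,\ud t\Big].
\]
The last term vanishes as $M\to\infty$, by \eqref{eq:hardy} and dominated convergence. Hence $U=V$. Every large solution lies between $V$ and $U$, so it equals $U$. By Step 1 the feedback $a^U$ is optimal.

{\bf Step 3.} Finally, suppose that $F\cap B_r(z)$ is polar for some $z\in\partial\Omega$ and $r>0$. Let $u$ be a large solution in $B_r(z)$, which exists by Theorem \ref{thm:wiener}. Start the feedback $a^u$ at $x\in\Omega\cap B_r(z)$. The state remains in $B_r(z)$, and up to each time $\tau_n\wedge T$ its law is equivalent to that of $x+\sqrt2W$. It therefore avoids the polar set, and the feedback belongs to $\cA_x$. Thus $V\le u$ on $\Omega\cap B_r(z)$, and $V$ is bounded near $z$.
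\end{proof}

\appendix
\section{Auxiliary results}

\subsection{A superharmonic majorant}
Here $N\ge3$. The next lemma is a special case of the Calder\'on--Zygmund theory for obstacle problems (cf.\ \cite{BDM}).

\begin{lemma}\label{lem:obst}
Let $K\subset\overline B_1$ be compact and $\kappa>\capa(K)$. Let $O=B_2$ or, if $K\cap B_{1/2}=\emptyset$, let $O=B_2\setminus\overline B_{1/4}$. There is a non-negative $\nu\in C_c^\infty(O)$ such that
\[
G\nu>1\ \text{ on }K,\qquad\|DG\nu\|_{L^p(\R^N)}+\|\nu\|_{L^1}\le C\kappa^{1/p}.
\]
\end{lemma}

\begin{proof}
We may assume $K\ne\emptyset$. Let $\cH$ be the Hilbert space of $\phi\in L^{2N/(N-2)}(\R^N)$ with $D\phi\in L^2$, with product $\langle\phi,\phi'\rangle=\int D\phi\cdot D\phi'$. For $\psi\in\cH$, let $R\psi$ be the element of least norm in $\{\phi\in\cH:\phi\ge\psi\}$. It satisfies
\begin{equation}\label{eq:vi}
\langle R\psi,\phi-R\psi\rangle\ge0\quad\text{for all }\phi\in\cH\text{ with }\phi\ge\psi.
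\end{equation}

{\bf Step 1.} Take $\phi=R\psi'-\psi'+\psi$ in \eqref{eq:vi}, and add the inequality with $\psi$ and $\psi'$ exchanged. This gives
\begin{equation}\label{eq:contr}
\|R\psi-R\psi'\|_\cH\le\|\psi-\psi'\|_\cH .
\end{equation}
Next suppose $\psi\le\psi'+b$ for a constant $b\ge0$, and let $z=(R\psi-R\psi'-b)^+\in\cH$. Then $R\psi-z\ge\psi$ and $R\psi'+z\ge\psi'$. So \eqref{eq:vi} gives $\|z\|_\cH^2=\langle R\psi-R\psi',z\rangle\le0$, that is, $R\psi\le R\psi'+b$. Choosing for $\psi'$ a translate of $\psi$ shows that $R$ does not increase Lipschitz constants.

{\bf Step 2.} Multiplying a nearly optimal test function by a fixed cut-off, we find $\psi\in C_c^\infty(O)$ with $\psi\ge2$ on $K$ and $\|D\psi\|_{L^p}^p\le C\kappa$. Let $\mathfrak m$ be the Hardy--Littlewood maximal function of $|D\psi|$. For $t>0$, the function $\psi$ is $C_Nt$-Lipschitz outside the bounded open set $\{\mathfrak m>t\}$ (cf.\ \cite[Sec.\ 6.6]{EG}). Let $\psi_t\in\cH$ be an extension of this restriction with the same Lipschitz constant. By Step 1 we have $|DR\psi_t|\le C_Nt$, and \eqref{eq:contr} gives
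\[
\big|\{|DR\psi|>2C_Nt\}\big|\le\frac{C}{t^2}\|\psi-\psi_t\|_\cH^2\le\frac C{t^2}\int_{\{\mathfrak m>t\}}\mathfrak m^2 .
\]
Multiply by $t^{p-1}$ and integrate in $t$. Since $p>2$, we obtain $\|DR\psi\|_{L^p}^p\le C\|\mathfrak m\|_{L^p}^p\le C\kappa$.

{\bf Step 3.} The function $R\psi$ is Lipschitz by Step 1 and superharmonic by \eqref{eq:vi}. It is non-negative, because $|R\psi|$ is a competitor with the same norm. So it is strictly positive. It is harmonic on $\{R\psi>\psi\}$, and hence $\nu_0=-\Delta R\psi$ is a measure supported in $\supp\psi$. Since $R\psi\in\cH$, we have $R\psi=G\nu_0$. Testing with a smooth compactly supported function equal to one on $B_2$ gives $\nu_0(\R^N)\le C\|DR\psi\|_{L^p}$. A sufficiently fine mollification of $\nu_0$ has the required properties.
\end{proof}

\end{document}
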